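\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\allowdisplaybreaks[2]
\newtheorem{problem}{Problem}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\MU}{\mathcal{U}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\MH}{\mathcal{H}}
\newcommand{\MB}{\mathcal{B}}
\newcommand{\MX}{\mathcal{X}}
\newcommand{\ME}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Existence and Sharp Regularity of Short Geodesics\\ in the Space of Positive Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

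\begin{document}
\maketitle

\begin{abstract}
We prove that Solomon's space of positive Lagrangians is locally geodesically convex, in every Calabi-Yau manifold and for closed Lagrangians of any topology. Two points of a $C^1$ ball of radius $\delta$ are joined by a geodesic that stays in the ball and is of class $C^k$ for $k\leq c/\delta$. The order $1/\delta$ is optimal. The same holds for almost calibrated $(1,1)$-forms, in every phase.
\end{abstract}

\section{Introduction}
\subsection{Background and Subject}
Our subject is the boundary value problem for geodesics in two infinite dimensional spaces that arise in mirror symmetry.

Let $(\MX,\omega,\Omega)$ be a Calabi-Yau manifold of complex dimension $n$. By this we mean only a K\"ahler manifold with a nowhere vanishing holomorphic $n$-form. An oriented Lagrangian is \emph{positive} if $\re\Omega$ restricts to a positive volume form on it. Fix a closed connected positive Lagrangian $M\subset\MX$, and let $\MO$ be the space of Lagrangians reached from $M$ by exact isotopies through positive Lagrangians. Solomon \cite{Sol13,Sol14} gave $\MO$ the Riemannian metric
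\begin{align}\label{metric}
\langle h_1,h_2\rangle_\Lambda=\int_\Lambda h_1h_2\re\Omega,\qquad\text{where }\int_\Lambda h_i\re\Omega=0,
\end{align}
and showed that its curvature is non-positive. A \emph{$C^k$ geodesic}, $k\geq2$, is a family of positive Lagrangians parametrized by a $C^k$ map $\Psi:[0,1]\times M\to\MX$ that satisfies
\begin{align}\label{geodesic}
\Psi_t^*(\iota_{\partial_t\Psi}\re\Omega)=0,\qquad \Psi_t^*(\iota_{\partial_t\Psi}\omega)=dh,
\end{align}
where $h$ is a function on $M$ independent of $t$. Geodesics are the basis of Solomon's approach to the existence and uniqueness of special Lagrangians.

The mirror space was introduced by Collins and Yau \cite{CY}. Now $(M,\omega)$ is a compact K\"ahler manifold of dimension $n$, $\alpha$ is a closed real $(1,1)$-form, $\Omega_\varphi=\omega+\ii(\alpha+\ii\partial\overline\partial\varphi)$, and $\hat\theta$ is the argument of $\int_M\Omega_0^n$. The space of almost calibrated forms is
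\[
\MH=\{\varphi\in C^\infty(M)\mid \re(e^{-\ii\hat\theta}\Omega_\varphi^n)>0\},
\]
with the $L^2$ metric of this volume form. Its geodesic equation is \cite{CY,CCL}
\begin{align}\label{dhym}
u_{tt}\re(e^{-\ii\hat\theta}\Omega_u^n)+n\ii\,\partial u_t\wedge\overline\partial u_t\wedge\im(e^{-\ii\hat\theta}\Omega_u^{n-1})=0 .
\end{align}

The first case of the existence problem for geodesics is the following.
\begin{problem}[Local Geodesic Problem]\label{ProbLocal}
Does every point of $\MO$, or of $\MH$, have a neighborhood in which any two points are joined by a geodesic? If so, how regular is the geodesic?
\end{problem}

For graphs in $\C^n$, Rubinstein and Solomon \cite{RS} showed that (\ref{geodesic}) is a degenerate elliptic equation and solved it in the viscosity sense; see also \cite{Del,Xu}. These solutions are not known to define submanifolds. Smooth geodesics with $O(n)$ symmetry were found in \cite{SY17}. The strongest results without symmetry are due to Solomon and Yuval \cite{SYa,SYb}. They construct geodesics of small open pieces near an intersection point of Maslov index $0$ or $n$. They also show that a given geodesic between two spheres meeting transversally in two points persists when the spheres are perturbed, with $\Psi\in C^{1,1}$ if the given one is $C^1$. In \cite[\S1.2]{SYa} they raise the problems of allowing other topologies and more critical points, and of proving existence a priori. In \cite[\S1.3.3]{SYb} they ask about higher regularity, and expect it to be limited in general.

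In $\MH$, weak geodesics with $C^{1,1}$ potentials exist when the lifted phase is hypercritical, $\hat\theta>(n-1)\pi/2$ \cite{CY,CCL}. For $|\hat\theta|<(n-1)\pi/2$ the convexity used in those proofs is lost \cite{Yuan}, and the non-degenerate special Lagrangian equation can have singular solutions \cite{NV}.

Much more is known for K\"ahler potentials. Chen, Feldman and Hu \cite{CFH} solved the analogue of Problem \ref{ProbLocal} in $C^k$-small neighborhoods, $k>4$, using holomorphic discs, and Hu \cite{Hu21} showed that the geodesics need not be smooth. Hyperk\"ahler rotation relates that theory to (\ref{geodesic}) on Ricci-flat surfaces, but no such relation is available for $n\geq3$. Later Hu \cite{Hu24} proved that $C^2$-small K\"ahler potentials are joined by a non-degenerate geodesic, and his proof uses no discs. He forms a quantity $Q$ from the first and second derivatives in the directions of the manifold only. As long as $Q$ is small, it is almost a subsolution of the linearized equation, uniformly in the elliptic regularization. A continuity argument keeps it small.

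We use this idea to solve Problem \ref{ProbLocal}. Let $(M,b)$ be a closed Riemannian manifold and $\MU$ an open neighborhood of the zero section in $T^*M\oplus\mathrm{Sym}^2T^*M$. Let $\Gamma$ assign smoothly to each $(x,p,H)\in\MU$ a symmetric bilinear form on $T_x^*M$. Call $u\in C^2([0,1]\times M)$ \emph{admissible} if $(x,\nabla u,\nabla^2u)\in\MU$ everywhere. Both geodesic equations are cases of the next problem, with $\epsilon=0$.

\begin{problem}[Dirichlet Problem and Its Elliptic Regularization]\label{ProbDir}
Given $\varphi_0,\varphi_1\in C^\infty(M)$ and $\epsilon\in[0,1]$, find an admissible $u$ with $u(0,\cdot)=\varphi_0$, $u(1,\cdot)=\varphi_1$ and
\begin{align}\label{eq}
F_\epsilon(u):=u_{tt}+\epsilon\Delta u-\Gamma(x,\nabla u,\nabla^2u)(\nabla u_t,\nabla u_t)=0\qquad\text{in }[0,1]\times M.
\end{align}
\end{problem}

In a chart we write the last term of $F_\epsilon$ as $G(z,H,w)$, where $z=(x,Du)$, $H=D^2u$ and $w=Du_t$. Our hypothesis on $G$ involves no concavity.

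\begin{definition}\label{Def}
Let $g(z,S,\xi)=\xi^*\gamma(z,S)\xi$, where $z$ is a real vector, $S$ and $\gamma$ are self-adjoint matrices over $\R$ or $\C$, and $\gamma$ is smooth. Define a vector $v$ and a self-adjoint matrix $a$ by
\begin{align}\label{va}
v=\gamma\xi,\qquad -D_Sg[X]=v^*Xv+\tr(aX).
\end{align}
We call $g$ \emph{elliptic of constant rank} if $a\geq0$ and $a$ has the same rank at all points with $\xi\neq0$. We say that $\Gamma$ is \emph{of geodesic type} if the following hold.
\begin{enumerate}
\item If $(x,p,H)$ and $(x,p,H')$ lie in $\MU$ and $H\leq H'$, then so does the segment between them.
\item Either $G$ is elliptic of constant rank over $\R$ in every chart (the real case), or $b$ is K\"ahler and in every holomorphic chart $G=g(z,(u_{j\overline l}),(u_{tj}))$ with $g$ elliptic of constant rank over $\C$ (the complex case).
\end{enumerate}
\end{definition}

\subsection{Main Results of the Paper}
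For a function $\varphi$ on $M$ put $\|\varphi\|=\max_M(|\nabla\varphi|^2+|\nabla^2\varphi|^2)^{1/2}$.

\begin{theorem}[Existence and Estimates for Equations of Geodesic Type]\label{ThmPDE}
Let $\Gamma$ be of geodesic type. There is $c=c(M,b,\Gamma)>0$ with the following property. If $k\geq2$ and
\[
\delta:=\max\{\|\varphi_0\|,\|\varphi_1\|\}\leq c/k,
\]
then Problem \ref{ProbDir} with $\epsilon=0$ has a unique admissible solution $u$. It lies in $C^k([0,1]\times M)$ and satisfies $\|u(t,\cdot)\|\leq\delta$ for all $t$. Its $C^k$ norm is bounded in terms of $k$, $(M,b,\Gamma)$ and the $C^{k+2}$ norms of $\varphi_0,\varphi_1$.
\end{theorem}

For a positive Lagrangian $M\subset\MX$, fix a metric $b$ on $M$ and a Weinstein neighborhood, that is, a symplectic identification of a neighborhood of $M$ with a disc bundle in $T^*M$. Let $\Lambda_\varphi$ be the graph of $d\varphi$. The set $\MB_\delta=\{\Lambda_\varphi\mid\varphi\in C^\infty(M),\ \|\varphi\|<\delta\}$ is a $C^1$ ball around $M$ in $\MO$.

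\begin{theorem}[Geodesics of Positive Lagrangians]\label{ThmLag}
For every closed connected positive Lagrangian $M$ in a Calabi-Yau manifold there is $c>0$ such that, for $k\geq2$ and $\delta\leq c/k$, any two points of $\MB_\delta$ are joined by a $C^k$ geodesic $\Lambda_{u(t,\cdot)}$ with $\|u(t,\cdot)\|<\delta$. It is the only $C^2$ geodesic of graphs with these ends, and no path in $\MB_\delta$ with these ends is shorter.
\end{theorem}

Nothing is assumed about the topology of $M$ or about how the two ends intersect. For the mirror statement, any given point of $\MH$ can be moved to $0$ by changing $\alpha$ within its class.

\begin{theorem}[Geodesics of Almost Calibrated Forms]\label{ThmdHYM}
Suppose $0\in\MH$, with any phase $\hat\theta$. There is $c>0$ such that, for $k\geq2$ and $\delta\leq c/k$, any two points of the ball $\{\|\varphi\|<\delta\}$ are joined by a $C^k$ solution of (\ref{dhym}) with $\|u(t,\cdot)\|<\delta$. It is the only almost calibrated $C^2$ solution with these ends, and no path in the ball with these ends is shorter.
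\end{theorem}

The radius $c/k$ has the right order, and $k=\infty$ is impossible.

\begin{theorem}[Sharpness]\label{ThmSharp}
Let $n\geq2$ and let $M$ be the real torus in the flat manifold $\MX=\C^n/(2\pi\Z)^n$. There are $\varphi_k\in C^\infty(M)$, $k\geq6$, with $\|\varphi_k\|_{C^l}\leq C_l/k$ for every $l$, such that no $C^k$ geodesic of graphs joins $M$ to $\Lambda_{\varphi_k}$. If $n=2$, no $C^k$ geodesic of any kind joins them. Likewise, on $\C^n/(2\pi\Z)^{2n}$ with $\omega=\ii\sum dz_j\wedge d\overline z_j$ and $\alpha=0$, no almost calibrated $C^k$ geodesic joins $0$ to $4\varphi_k(\re z)$.
\end{theorem}

\begin{remark}
These theorems answer Problem \ref{ProbLocal}. They say nothing about distant endpoints. In particular they do not contain the persistence theorem of \cite{SYa,SYb}, which allows long geodesics between spheres.
\end{remark}

\subsection{Notation}
The operators $\nabla$ and $\Delta$ belong to $b$, and $D$ denotes coordinate derivatives on $M$. None of them involves $t$. We write $U_j=\nabla^ju$, and $D^ju$ for the array of all partial derivatives of order $j$. Norms of arrays are Euclidean, summed over all ordered index tuples.

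From now on $v$ and $a$ are defined by (\ref{va}) for the real function $G$, unless stated otherwise. Lemma \ref{LemReal} shows that $a\geq0$ in the complex case too. The linearization of $F_\epsilon$ at $u$ is
\[
Lf=f_{tt}-2v\cdot Df_t+\tr\big((a+vv^T)D^2f\big)-G_p\cdot Df+\epsilon\Delta f ,
\]
with symbol $(\xi_0-v\cdot\xi)^2+a(\xi,\xi)+\epsilon|\xi|^2$. Note that $L1=Lt=0$ and $L(t^2)=2$. Written with covariant derivatives, $L$ acts on time dependent tensors $U$, and
\begin{align}\label{square}
L|U|^2=2\langle U,LU\rangle+2|dU|_L^2,\qquad |dU|_L^2:=|U_t-\nabla_vU|^2+(a^{pq}+\epsilon b^{pq})\langle\nabla_pU,\nabla_qU\rangle .
\end{align}
On the arrays $D^ju$, both $L$ and $d$ act entry by entry. We put
\[
\mu=|w|^2+\epsilon,\qquad e_j=|dU_j|_L,\qquad \kappa^2=e_1^2+e_2^2+\epsilon,\qquad \Sigma_j=\epsilon+\sum_{i<j}e_i^2 .
\]
Unless stated otherwise, $C$ depends only on $(M,b,\Gamma)$, and not on $\epsilon$, $j$ or $k$.

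\subsection{Structure of the Paper}
In section \ref{sec:eq} we show that both geodesic equations are of geodesic type, and we estimate $LU_j$. In \cite{Hu24} the corresponding estimate comes from explicit identities for the complex Monge-Amp\`ere operator. Here it comes from Lemma \ref{LemStructure}, which uses only ellipticity and constant rank.

In section \ref{sec:Q} we extend Hu's quantity to
\[
Q=|\nabla u|^2+|\nabla^2u|^2+\sum_{j=3}^k\lambda_j^2|\nabla^ju|^2,
\]
with very small weights $\lambda_j$, and show that $LQ\geq-\epsilon$ as long as $Q\leq(c_0/k)^2$. We then bound the time derivatives and prove existence by continuity.

Theorem \ref{ThmSharp} is proved in Appendix \ref{app:torus}, and the statements about length in Appendix \ref{app:length}.

\section{Equations for $u$ and $\nabla^ju$}\label{sec:eq}
\subsection{Equations for the Potential}\label{sec:potential}
Let $(x,p)$ be canonical coordinates on the Weinstein neighborhood, with $\omega=\sum dx_j\wedge dp_j$. The fibers are Lagrangian, hence totally real. So the $(1,0)$-forms have a unique basis
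\[
\beta_j=\sum_lP_{jl}(x,p)\,dx_l+\ii\,dp_j .
\]
Since $\omega$ is a positive $(1,1)$-form, $P$ is symmetric and $\re P>0$. Write $\Omega=\rho(x,p)\,\beta_1\wedge\dots\wedge\beta_n$.

On the graph of $du$ the form $\Omega$ restricts to $\rho\det(P+\ii H)\,dx$. Let $\sigma$ be its real part and $\Theta$ its argument. The bundle of jets $(x,p,H)$ retracts to the zero section, so $\Theta$ has a unique continuous real lift with $|\Theta|<\pi/2$ there. We take $\MU=\{|\Theta|<\pi/2\}$.

Let $f(t,x)=(x,Du)$. For any function $\psi(t,x)$,
\[
d\psi\wedge f^*\Omega=\rho\det\begin{pmatrix}\psi_t&D\psi^T\\ \ii w&P+\ii H\end{pmatrix}dt\wedge dx .
\]
Expanding by the Schur complement and taking real parts gives
\begin{align}\label{wedge}
d\psi\wedge f^*\re\Omega=\big(\psi_t-\Gamma(D\psi,w)\big)\,dt\wedge\sigma,\qquad \Gamma=-\frac{\im\big(e^{\ii\Theta}(P+\ii H)^{-1}\big)}{\cos\Theta}.
\end{align}

\begin{lemma}\label{LemLag}
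Let $k\geq2$, $\epsilon=0$, and let $\Gamma$ be given by (\ref{wedge}). Suppose the jets of $\varphi_0,\varphi_1$ lie in $\MU$. A $C^{k+2}$ solution of Problem \ref{ProbDir} gives a $C^k$ geodesic $\Lambda_{u(t,\cdot)}$. Conversely, every $C^k$ geodesic of graphs from $\Lambda_{\varphi_0}$ to $\Lambda_{\varphi_1}$ comes from a $C^k$ solution.
\end{lemma}
\begin{proof}
By (\ref{wedge}), the kernel of $f^*\re\Omega$ is spanned by $\partial_t-v$, where $v=\Gamma w$. So $\Psi_t=f_t\circ\phi_t$ satisfies the first equation in (\ref{geodesic}) exactly when $\partial_t\phi_t=-v\circ\phi_t$. In that case
\[
\Psi_t^*(\iota_{\partial_t\Psi}\omega)=-d(u_t\circ\phi_t),\qquad \partial_t(u_t\circ\phi_t)=F_0(u)\circ\phi_t .
\]
This proves the first statement. For the converse, let $\phi_t$ be the projection of $\Psi_t$ to $M$. The second equation in (\ref{geodesic}) shows that $\Psi_t(M)$ is the graph of $du$, where $u=\varphi_0-\int_0^th\circ\phi_s^{-1}ds$. After adding a constant to $h$ we have $u(1,\cdot)=\varphi_1$. Positivity and continuity make $u$ admissible. Finally $u_t\circ\phi_t=-h$ gives $F_0(u)=0$.
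\end{proof}

For equation (\ref{dhym}) we use holomorphic coordinates and put
\[
P=(\omega_{j\overline l})+\ii(\alpha_{j\overline l}),\qquad \rho=e^{-\ii\hat\theta},\qquad S=(u_{j\overline l}),\qquad \xi=(u_{tj}).
\]
Define $\sigma=\re(\rho\,\Omega_u^n)$, and define $\Theta$ and $\MU$ as before. Differentiating the determinant gives $n\ii\,\partial u_t\wedge\overline\partial u_t\wedge\Omega_u^{n-1}=\xi^*(P+\ii S)^{-1}\xi\;\Omega_u^n$. So both geodesic equations read $u_{tt}=g$, where
\begin{align}\label{model}
g(z,S,\xi)=-\frac{\im\big(e^{\ii\Theta}\,\xi^*(P+\ii S)^{-1}\xi\big)}{\cos\Theta},\qquad \Theta=\arg\big(\rho\det(P+\ii S)\big).
\end{align}
In the Lagrangian case $S=H$ and $\xi=w$. In both cases $P=P_1+\ii P_2$ with $P_1,P_2$ self-adjoint and $P_1>0$.

\begin{lemma}\label{LemType}
Both equations are of geodesic type.
\end{lemma}
\begin{proof}
Put $B=P_1^{-1/2}$, $A=B(P_2+S)B$ and $y=B\xi$. Then $\Theta=\arg\rho+\tr\arctan A$ is non-decreasing in $S$, which gives the first condition.

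Let $R=(I+A^2)^{-1}$, $\tau=\tan\Theta$ and $q=Ry$. In the variables $(A,y)$ we have $g=y^*(A-\tau)Ry$ and $v=(A-\tau)q$. When $A$ varies in the direction $X$,
\[
\delta R=-R(AX+XA)R,\qquad \delta(AR)=R(X-AXA)R,\qquad \delta\tau=(1+\tau^2)\tr(RX).
\]
Hence $\delta g+v^*Xv=(1+\tau^2)\big(q^*Xq-(y^*Ry)\tr(RX)\big)$, which means
\[
a=(1+\tau^2)\big((y^*Ry)R-Ryy^*R\big).
\]
By the Cauchy-Schwarz inequality for $R$, this matrix is non-negative, and for $y\neq0$ its kernel is the line through $y$. In the variables $(S,\xi)$ it is replaced by $BaB$. So the rank is always $n-1$.
\end{proof}

\subsection{Derivatives of $G$}
The operator $L$ degenerates as $\epsilon\to0$, so the good term in (\ref{square}) controls only some derivatives of $U$. The next lemma says that every term produced by differentiating the equation has two factors of the controlled kind. For a direction $\Xi=(Z,X,Y)$ at a point $(z,S,\xi)$, put
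\[
[\Xi]=|Y-Xv|+|a^{1/2}X|+|\xi||Z| .
\]

\begin{lemma}\label{LemStructure}
Let $g$ be elliptic of constant rank, with $v,a$ as in (\ref{va}), and let $K$ be a compact subset of the domain of $\gamma$. For each $m\geq2$ there is $C_m$ such that, for $(z,S)\in K$ and all $\xi$,
\begin{align}\label{structure}
|D^mg[\Xi_1,\dots,\Xi_m]|\leq C_m\sum_{i<j}[\Xi_i][\Xi_j]\prod_{l\neq i,j}(|Z_l|+|X_l|).
\end{align}
\end{lemma}
\begin{proof}
If $\xi$ and all $Y_i$ are multiplied by $s>0$, both sides are multiplied by $s^2$. Both sides are continuous in $\xi$. So we may assume $|\xi|=1$. We work on $K'\times\{\frac12\leq|\xi|\leq2\}$, where $K'$ is a compact neighborhood of $K$. Since the rank is constant, the positive eigenvalues of $a$ are bounded below on this set. If $\Pi$ is the orthogonal projection to $\ker a$, then
\begin{align}\label{proj}
|X-\Pi X\Pi|\leq2|(I-\Pi)X|\leq C\min\{|aX|,|a^{1/2}X|\}.
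\end{align}

\emph{Step 1: null directions.} Let $e\in\ker a(q)$ at a point $q=(z,S,\xi)$, and let $c=e^*v(q)$. By (\ref{va}), at every point $q'$,
\[
|c|^2-Dg(q')[(0,ee^*,ce)]=|c-e^*v(q')|^2+e^*a(q')e\geq0 ,
\]
with equality at $q'=q$. So the differential of the left side vanishes at $q$. A self-adjoint $X$ with $aX=0$ is a real combination of such matrices $ee^*$. Therefore $D^2g(q)[(0,X,Xv),\,\cdot\,]=0$ whenever $aX=0$. Applying this to $\Pi X\Pi$ and using (\ref{proj}), we get for all $X,Y$
\begin{align}\label{second}
|D^2g(q)[(0,X,Y),\,\cdot\,]|\leq C(|Y-Xv|+|aX|).
\end{align}

\emph{Step 2: $Dg$ is constant along null segments.} Fix $q$ with $(z,S)\in K$ and $|\xi|=1$. From now on $v,a$ are taken at $q$. Let $X$ be small with $aX=0$, and put
\[
q_s=(z,S+sX,\xi+sXv),\qquad \ell(s)=Dg(q_s)-Dg(q),\qquad 0\leq s\leq1 .
\]
By (\ref{va}), $|v(q_s)-v|+|a(q_s)-a|\leq C|\ell(s)|$. So (\ref{second}) at $q_s$ gives
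\[
|\ell'(s)|\leq C\big(|X(v-v(q_s))|+|(a(q_s)-a)X|\big)\leq C|\ell(s)| .
\]
Since $\ell(0)=0$, we have $\ell\equiv0$.

\emph{Step 3: Taylor expansion.} For a general $\Xi$ put $\zeta=Y-Xv$ and $\gamma'=\gamma(z+Z,S+X)$. Then
\begin{align}\label{taylor}
g(q+\Xi)-g(q)-Dg(q)[\Xi]=\zeta^*\gamma'\zeta+2\re\big(\zeta^*R_1(Z,X)\big)+R_2(Z,X),
\end{align}
where
\[
R_1=\gamma'(\xi+Xv)-v,\qquad R_2=g\big(q+(Z,X,Xv)\big)-g(q)-Dg(q)[(Z,X,Xv)] .
\]
By Step 2, $R_1$ and $DR_2$ vanish near $0$ on the linear space $\mathcal N=\{(0,X)\mid aX=0\}$. So a derivative of $R_1$ at $0$ vanishes if all its arguments lie in $\mathcal N$. A derivative of $R_2$ at $0$ vanishes if all but one of them do.

Differentiate (\ref{taylor}) $m$ times at $\Xi=0$, and split each argument of $R_1,R_2$ as
\[
(Z_i,X_i)=(0,\Pi X_i\Pi)+(Z_i,X_i-\Pi X_i\Pi).
\]
The first summand lies in $\mathcal N$. By (\ref{proj}) the second has norm at most $C[\Xi_i]$, and also $|\zeta_i|\leq[\Xi_i]$. In every non-zero term, two different indices $i$ enter through $\zeta_i$ or a second summand, and we can choose these two to include all factors $\zeta_i$. Each other index $l$ contributes at most $C(|Z_l|+|X_l|)$. This proves (\ref{structure}).
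\end{proof}

The observation in Step 1, that a non-negative symbol is stationary where it vanishes, is classical in the linear theory \cite{OR}.

\begin{lemma}\label{LemReal}
In the complex case the real function $G$ also has $a\geq0$ and satisfies (\ref{structure}).
\end{lemma}
\begin{proof}
Let $T$ be the constant matrix with $(\partial f/\partial z_j)=T\,Df$. Then $G(z,H,w)=g(z,THT^*,Tw)$. Let $\hat v,\hat a$ belong to $g$. Comparing first derivatives gives
\[
T^*\hat v=v+\ii v',\qquad a=v'v'^T+\re(T^*\hat aT)\geq0,
\]
for a real vector $v'$. For real symmetric $X$ it follows that $|a^{1/2}X|^2=|Xv'|^2+|\hat a^{1/2}TX|^2$. Also
\[
TY-TXT^*\hat v=T(Y-Xv-\ii Xv').
\]
So the bracket of $(Z,TXT^*,TY)$ for $g$ is at most a constant times the bracket of $(Z,X,Y)$ for $G$. Now apply Lemma \ref{LemStructure} to $g$.
\end{proof}

\subsection{Equations for $\nabla^ju$}
Since $G$ is quadratic in $w$, on compact subsets of $\MU$ we have $|v|\leq C|w|$ and $|a|+|G_z|\leq C|w|^2$. Fix $r\in(0,1)$ so small that $\{|p|^2+|H|^2\leq r^2\}$ lies in $\MU$ and that, on this set,
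\begin{align}\label{r}
r|v|\leq|w|/4 .
\end{align}

\begin{proposition}\label{PropLU}
Let $u$ be a smooth solution of (\ref{eq}). At a point where $|U_1|^2+|U_2|^2\leq r^2$,
\begin{align}\label{low}
\mu\leq4\kappa^2,\qquad |LU_1|+|LU_2|\leq C\kappa^2 .
\end{align}
If moreover $j\geq3$ and $|U_i|\leq N$ for all $i<j$, then
\begin{align}\label{high}
|LU_j|\leq C\big(j\kappa e_j+j^2\kappa^2|U_j|\big)+C(j,N)\,\Sigma_j .
\end{align}
\end{proposition}
\begin{proof}
We have $(\partial_t-\nabla_v)U_1=w-U_2v$. By (\ref{r}) this gives $|w|\leq2e_1$, hence $\mu\leq4\kappa^2$.

We compute at the center of a chart, holomorphic in the complex case, in which $b_{pq}=\delta_{pq}+O(|x|^2)$. Locally on $M$ such charts can be chosen to depend smoothly on the center. Regarding the center as an extra component of $z$, we see that the constants in (\ref{structure}) are uniform.

For an index tuple $I$ let $\Xi_I=(Z_I,X_I,Y_I)=\partial_I(z,H,w)$. Applying $\partial_I$ with $|I|=j$ to (\ref{eq}) gives
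\begin{align}\label{faa}
L\partial_Iu=\sum D^mG[\Xi_{I_1},\dots,\Xi_{I_m}]+G_x\partial_Ix-\epsilon[\partial_I,\Delta]u .
\end{align}
The sum runs over all partitions of the $j$ positions of $I$ into $m\geq2$ blocks. The term $G_x\partial_Ix$ appears only for $j=1$. Since $Y_I-X_Iv=(\partial_t-v\cdot D)D\partial_Iu$ and $X_I=D(D\partial_Iu)$, for each $s\geq1$ we have
\begin{align}
\Big(\sum_{|I|=s}[\Xi_I]^2\Big)^{1/2}&\leq2|dD^{s+1}u|_L+|w|\,(C+|D^{s+1}u|),\label{bracket}\\
\Big(\sum_{|I|=s}(|Z_I|+|X_I|)^2\Big)^{1/2}&\leq C+|D^{s+1}u|+|D^{s+2}u| .\label{plain}
\end{align}

We use three facts about the chart.
\begin{itemize}
\item[(a)] At the center, $[\partial_I,\Delta]u$ has order at most $j$. It has $\binom j2+j$ terms of order $j$, each a contraction of $D^ju$ with a bounded array in at most two slots.
\item[(b)] The difference $U_j-D^ju$ is a combination of $Du,\dots,D^{j-1}u$, or equally of $U_1,\dots,U_{j-1}$, with smooth coefficients $\chi(x)$. Each of these satisfies $|d\chi|_L^2+|L\chi|\leq C_\chi\mu$.
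\item[(c)] At the center, $e_j$ can be computed entry by entry. The tensor $LU_j$ differs from its entrywise version by at most $Cj\mu|U_j|$, since each slot contributes one derivative of the Christoffel symbols.
\end{itemize}

For $j\leq2$, (b) and (c) give $|D^ju|\leq C$ and $|dD^ju|_L\leq C\kappa$. So (\ref{bracket}) gives
\begin{align}\label{single}
\sum_{|I|=1}[\Xi_I]^2\leq C\kappa^2 .
\end{align}
By (\ref{faa}), (\ref{structure}) and (a), $|LDu|+|LD^2u|\leq C\kappa^2$. Then (b), (c) and the product rule give (\ref{low}).

Let $j\geq3$, and write $C'$ for constants that may depend on $j$ and $N$. Note that $\kappa^2\leq\Sigma_j$. By (b) and (c),
\begin{align*}
|D^iu|&\leq C',& |dD^iu|_L&\leq C'\Sigma_j^{1/2}\qquad(i<j),\\
|D^ju|&\leq|U_j|+C',& |dD^ju|_L&\leq e_j+C'\Sigma_j^{1/2}.
\end{align*}
Apply (\ref{structure}) to each term of the sum in (\ref{faa}). In each resulting product two blocks are bracketed and the others are not. An unbracketed block has size at most $j-2$. By (\ref{bracket}) and (\ref{plain}), the quantities $|D^ju|$ and $|dD^ju|_L$ occur in only two kinds of products.
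\begin{itemize}
\item A bracketed block has size $j-1$. Then $m=2$, and there are $j$ such products. As an array in $I$, each has norm at most $C\kappa\big(|dD^ju|_L+\kappa(1+|D^ju|)\big)$, by (\ref{single}).
\item An unbracketed block has size $j-2$. Then $m=3$, the bracketed blocks are single indices, and there are $\binom j2$ such products. Each has norm at most $C\kappa^2(|D^ju|+C')$.
\end{itemize}
Only $C_2$ and $C_3$ enter these bounds, so $C$ does not depend on $j$. Every other product is at most $C'\Sigma_j$. Together with (a) this gives
\[
|LD^ju|\leq C\big(j\kappa e_j+j^2\kappa^2|U_j|\big)+C'\Sigma_j .
\]
The same expansion gives $|LD^iu|\leq C'\Sigma_j$ for $i<j$. Now (b), (c) and the product rule give (\ref{high}).
\end{proof}

\section{Estimates of the Derivatives of $u$}\label{sec:Q}
\subsection{Computation and Estimates for $LQ$}
We choose weights $1=\lambda_1=\lambda_2\geq\lambda_3\geq\dots\geq\lambda_k>0$ one after another, subject to
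\begin{align}\label{weights}
2^{j+1}\,C(j,1/\lambda_{j-1})\,\lambda_j\leq\lambda_{j-1}^2\qquad(j\geq3),
\end{align}
where $C(j,N)$ is the constant in (\ref{high}). The weights $\lambda_3,\dots,\lambda_k$ can be as small as we like. Put
\[
Q=\sum_{j=1}^k\lambda_j^2|U_j|^2,\qquad E=\sum_{j=1}^k\lambda_j^2e_j^2 .
\]

\begin{proposition}\label{PropQ}
There is $c_0=c_0(M,b,\Gamma)\in(0,r)$ with the following property. If $k\geq2$, $\epsilon>0$, and $u$ is a smooth solution of (\ref{eq}) with $Q\leq(c_0/k)^2$ on $[0,1]\times M$, then
\[
Q\leq\max_{\{0,1\}\times M}Q+\epsilon .
\]
\end{proposition}
\begin{proof}
For $j=1,2$, (\ref{square}) and (\ref{low}) give $L|U_j|^2\geq2e_j^2-C\sqrt Q\,\kappa^2$.

Let $j\geq3$. Since $Q\leq1$, (\ref{high}) holds with $N=1/\lambda_{j-1}$. Using $2Cj\kappa e_j|U_j|\leq e_j^2+C^2j^2\kappa^2|U_j|^2$, we get
\[
L|U_j|^2\geq e_j^2-Cj^2\kappa^2|U_j|^2-2C(j,1/\lambda_{j-1})\,|U_j|\,\Sigma_j .
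\]
Multiply by $\lambda_j^2$. We have $\lambda_j|U_j|\leq1$ and $\lambda_{j-1}^2\Sigma_j\leq E+\epsilon$. So by (\ref{weights}) the last term contributes at least $-2^{-j}(E+\epsilon)$. Sum over $j$ and use $\kappa^2\leq E+\epsilon$:
\[
LQ\geq E-\Big(C\sqrt Q+Ck^2Q+\frac14\Big)(E+\epsilon).
\]
Choose $c_0$ with $Cc_0+Cc_0^2\leq\frac34$. Then $LQ\geq-\epsilon$, so $L(Q+\epsilon t^2)>0$. Hence $Q+\epsilon t^2$ has no interior maximum.
\end{proof}

\subsection{Estimating the Time Derivatives}
In \cite{Hu24} the regularized solutions are supplied by the theory of the Monge-Amp\`ere equation. Here we must construct them, so we also need bounds in the $t$ direction.

\begin{lemma}\label{LemComp}
Let $\epsilon\geq0$ and let $u,u'$ be admissible, with $F_\epsilon(u)\geq F_\epsilon(u')$. Then $u-u'$ attains its maximum on $\{0,1\}\times M$.
\end{lemma}
\begin{proof}
Otherwise $u-u'+\eta t^2$ has an interior maximum for some $\eta>0$. At that point $Du=Du'$, and the space-time Hessian of $u'$ is at least that of $u+\eta t^2$. By the first condition of Definition \ref{Def}, $F_\epsilon$ is defined on the segment between the two Hessians. It is non-decreasing along this segment, because its symbol is non-negative. So $F_\epsilon(u')\geq F_\epsilon(u)+2\eta$, a contradiction.
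\end{proof}

\begin{proposition}\label{PropTime}
Let $k\geq4$ and $\epsilon>0$. Let $u$ be a smooth solution of Problem \ref{ProbDir} with $|U_1|^2+|U_2|^2\leq r^2$. Suppose that $|U_j|\leq N$ for $j\leq k$ and $|\varphi_0|,|\varphi_1|\leq N$. Then the norm of $u$ in $C^{k-1}([0,1]\times M)$ is bounded in terms of $k$, $N$ and $(M,b,\Gamma)$, independently of $\epsilon$.
\end{proposition}
\begin{proof}
Constants in this proof may depend on $k$ and $N$.

We have $F_\epsilon\big(\varphi_0\pm B(t-t^2/2)\big)=\mp B+\epsilon\Delta\varphi_0$. For large $B$, Lemma \ref{LemComp} places $u$ between these two functions. So $|u_t|\leq B$ at $t=0$, and in the same way at $t=1$. Since $Lu_t=0$, we get $|u_t|\leq B$ everywhere.

Fix any $t_1\in[0,1]$, put $s=|t-t_1|$, and let
\[
W=\big(U_j(t,x)-U_j(t_1,x)\big)_{1\leq j\leq k-2}.
\]
Interpolation on $M$ between $C^0$ and $C^k$ gives $|W|\leq Cs^{2/k}$. For $j\leq k-2$ the tensor $U_j(t_1,\cdot)$ is independent of $t$ and bounded in $C^2$, so
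\[
|LU_j(t_1,\cdot)|+|dU_j(t_1,\cdot)|_L^2\leq C\mu .
\]
Applied to the first component of $W$, the operator $\partial_t-\nabla_v$ gives $w-(U_2-U_2(t_1,\cdot))v$. By (\ref{r}) this has norm at least $|w|/2$. Hence $\mu\leq4|dW|_L^2+\epsilon$. Together with Proposition \ref{PropLU}, this gives a constant $K$ such that
\[
|LW|\leq K(|dW|_L^2+\epsilon).
\]

We treat this as a small solution of a system with quadratic growth, as in \cite{HW}. Choose $s_0\in(0,\frac12]$, independent of $t_1$ and $\epsilon$, so that $2K|W|\leq1$ for $s\leq s_0$. One of the intervals $[t_1,t_1+s_0]$ and $[t_1-s_0,t_1]$ lies in $[0,1]$, and we work over it. For $\eta\in(0,1)$ let
\[
f=(|W|^2+\eta^2)^{1/2}+K|W|^2+Ks^2 .
\]
By (\ref{square}) and the Cauchy-Schwarz inequality, $L(|W|^2+\eta^2)^{1/2}\geq-|LW|$. So
\[
Lf\geq-(1+2K|W|)\,|LW|+2K|dW|_L^2+2K\geq2K-2K\epsilon\geq0 .
\]
Now $f=\eta$ at $s=0$, $f\leq C$ at $s=s_0$, and $Ls=0$. The maximum principle gives $f\leq\eta+Cs/s_0$. Let $\eta\to0$ and then $s\to0$. Since $t_1$ was arbitrary,
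\[
|\nabla^ju_t|\leq C\quad\text{on }[0,1]\times M,\qquad 0\leq j\leq k-2 .
\]

It remains to bound $\partial_t^iD^ju$ for $i\geq2$ and $i+j\leq k-1$. Applying $\partial_t^{i-2}D^j$ to (\ref{eq}) expresses it through derivatives of total order at most $i+j$ with at most $i-1$ time derivatives. Induction on $i$ finishes the proof.
\end{proof}

\subsection{The Continuity Argument}
\begin{proof}[Proof of Theorem \ref{ThmPDE}]
Uniqueness follows from Lemma \ref{LemComp}. Put $c=c_0/4$, $k'=k+2$ and $d=c_0/k'$, so that $\delta\leq d/2$. Let $0<\eta,\epsilon\leq d^2/4$. Form $Q$ with derivatives up to order $k'$, using weights so small that $Q\leq\delta^2+\eta$ for the functions $\varphi_0,\varphi_1$. The weights depend on $\eta$ and on bounds for the $C^{k'}$ norms of the data, but not on $\epsilon$.

Let $J$ be the set of $\theta\in[0,1]$ for which Problem \ref{ProbDir} with data $\theta\varphi_0,\theta\varphi_1$ has a smooth solution with $Q<d^2$. It contains $0$, with solution $u=0$.

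The set $J$ is open. Indeed, $L$ is uniformly elliptic and has no zeroth order term, so its Dirichlet problem is uniquely solvable in H\"older spaces \cite[Chapter 6]{GT}. The implicit function theorem in $C^{k',1/2}$ gives solutions for nearby $\theta$, still with $Q<d^2$. They are smooth by elliptic regularity.

The set $J$ is closed. For $\theta\in J$, Proposition \ref{PropQ} improves the bound to
\begin{align}\label{improved}
Q\leq\delta^2+\eta+\epsilon\leq\tfrac34d^2 .
\end{align}
By Proposition \ref{PropTime}, the solutions are bounded in $C^{k+1}\subset C^3$, uniformly in $\theta$ and $\epsilon$. For fixed $\epsilon$ the equation is then uniformly elliptic, and the Schauder estimates bound all higher derivatives. A limit of these solutions is a smooth solution that satisfies (\ref{improved}).

So $1\in J$. As $\epsilon\to0$, a subsequence of the solutions converges in $C^k$ to a solution $u$ with $\epsilon=0$ and $\|u(t,\cdot)\|^2\leq\delta^2+\eta$. By uniqueness $u$ does not depend on $\eta$. Taking $\eta=d^2/4$ gives the stated $C^k$ bound. Letting $\eta\to0$ gives $\|u(t,\cdot)\|\leq\delta$.
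\end{proof}

\begin{proof}[Proof of Theorems \ref{ThmLag} and \ref{ThmdHYM}]
By Lemma \ref{LemType}, Theorem \ref{ThmPDE} applies to both equations. We use it with $k+3$ in place of $k$, after dividing $c$ by $3$. For Lagrangians, Lemma \ref{LemLag} then gives existence and uniqueness. For (\ref{dhym}), an almost calibrated $C^2$ solution starting at $\varphi_0$ is admissible by continuity, so it is the one we found. The statements about length are proved in Appendix \ref{app:length}.
\end{proof}

\appendix
\section{Sharpness on the Flat Torus}\label{app:torus}
We prove Theorem \ref{ThmSharp}. The obstruction is a resonance at a saddle point. Obstructions of this local kind were found for K\"ahler potentials in \cite{LV} and \cite{Hu21}.

Let $n=2$, with $z_j=x_j+\ii p_j$, $\omega=\sum dx_j\wedge dp_j$ and $\Omega=dz_1\wedge dz_2$. Let $\varphi_*$ be a Morse function on $M$ with exactly four critical points that equals $x_1x_2$ near $0$. One is obtained from $\cos x_1-\cos x_2$ by the Morse lemma and a diffeomorphism of $M$. Let $\chi$ be a cut-off function supported near $0$ and equal to $1$ near $0$. Put $m=k-3\geq3$, $\vartheta=\pi/m$ and
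\[
\varphi_k=(\tan\vartheta)\,\varphi_*+\eta\chi x_1^m .
\]
We take $\eta>0$ so small that $\varphi_k$ is Morse with four critical points and $\eta\|\chi x_1^m\|_{C^m}\leq1/m$. Then $\|\varphi_k\|_{C^l}\leq C_l/k$.

\begin{proposition}\label{PropSharp}
No $C^{m+1}$ geodesic joins $M$ to $\Lambda_{\varphi_k}$.
\end{proposition}
\begin{proof}
Suppose $\Psi$ is one. We may assume that $\Psi_0$ is the inclusion. The local coordinates $\zeta_1=x_1+\ii p_2$ and $\zeta_2=x_2-\ii p_1$ satisfy
\[
d\zeta_1\wedge d\zeta_2=\re\Omega-\ii\,\omega .
\]
Write $\zeta(t,x)\in\C^2$ for $\Psi$ in these coordinates. By (\ref{geodesic}) and Cartan's formula, $\Psi_t^*\re\Omega$ does not depend on $t$. So for each $t$
\[
d\zeta_1\wedge d\zeta_2=dx_1\wedge dx_2,\qquad \partial_t\zeta_1\,d\zeta_2-\partial_t\zeta_2\,d\zeta_1=-\ii\,dh .
\]
Let $V$ be the $C^m$ vector field with $\iota_V(dx_1\wedge dx_2)=-dh$. Since $d\zeta_1,d\zeta_2$ are independent over $\C$,
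\begin{align}\label{linear}
\partial_t\zeta=\ii\,V\zeta .
\end{align}

Let $q$ be a zero of $V$. Then $N=DV(q)$ is a real trace-free matrix. By (\ref{linear}), $\Psi_t(q)=q$ for all $t$, so $q$ is a critical point of $\varphi_k$. Also $D\zeta(t,q)=e^{\ii tN}$, so the tangent plane of $\Lambda_{\varphi_k}$ at $q$ is $e^{\ii N}\R^2$. This plane is transverse to $\R^2$, so $N$ is invertible. Thus $h$ is a Morse function on the torus and has at least four critical points. Therefore every critical point of $\varphi_k$ is a zero of $V$. We take $q=0$.

Near $0$ the Lagrangian $\Lambda_{\varphi_k}$ is given by
\begin{align}\label{end}
\zeta_1=(1+\ii\tan\vartheta)x_1,\qquad \zeta_2=(1-\ii\tan\vartheta)x_2-\ii\,m\eta x_1^{m-1}.
\end{align}
Comparing tangent planes gives $\sin N=\tan\vartheta\,\diag(1,-1)\cos N$. Since $N^2$ is a real scalar, $\cos N=c_1I$ and $\sin N=c_2N$, with real $c_1,c_2$ that are not both zero. It follows that
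\[
N=\nu\diag(1,-1),\qquad \nu\in\vartheta+\pi\Z .
\]

The matrices $j\nu-N$ are invertible for $j\geq2$. So we can solve successively for the coefficients of a real curve $\gamma(s)=\sum_{j=1}^{m-1}\gamma_js^j$, with $\gamma_1=(1,0)$, such that $V(\gamma(s))=\nu s\gamma'(s)+O(s^m)$. By (\ref{linear}), the function $Z(t,s)=\zeta(t,\gamma(s))$ satisfies $\partial_tZ=\ii\nu s\,\partial_sZ+O(s^m)$. Since $Z(0,s)=\gamma(s)$, comparing Taylor coefficients gives
\[
Z(1,s)=\sum_{j=1}^{m-1}e^{\ii j\nu}\gamma_js^j+O(s^m).
\]
This curve lies on $\Lambda_{\varphi_k}$, so (\ref{end}) gives
\[
\im\big(e^{\ii\vartheta}Z_2(1,s)\big)=-m\eta\cos\vartheta\,\big(\re Z_1(1,s)\big)^{m-1}.
\]
On the left, the coefficient of $s^{m-1}$ is a multiple of $\sin(\vartheta+(m-1)\nu)=\pm\sin m\vartheta=0$. On the right it is $-m\eta\cos\vartheta\cos^{m-1}\nu\neq0$. This is a contradiction.
\end{proof}

This proves the statement for $n=2$. For general $n$, regard $\varphi_k$ as a function of the first two variables. By Lemma \ref{LemLag}, a $C^k$ geodesic of graphs comes from a $C^k$ solution $u$. By Lemma \ref{LemComp} and translation invariance, $u$ depends only on $(t,x_1,x_2)$. So it solves the equation for $n=2$, and it gives a geodesic of class $C^{k-2}=C^{m+1}$. This contradicts Proposition \ref{PropSharp}.

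In the same way, a $C^k$ solution of (\ref{dhym}) from $0$ to $4\varphi_k(\re z)$ has the form $4u(t,\re z_1,\re z_2)$. Then $S=D^2u$ and $\xi=2Du_t$ in (\ref{model}), so $u$ solves the Lagrangian equation, which is again impossible. Theorem \ref{ThmSharp} follows.

\section{The Length of the Geodesics}\label{app:length}
Let $\sigma$ be the volume form of section \ref{sec:potential}. For any admissible path $u$ and any function $\psi(t,x)$,
\begin{align}\label{transport}
\frac{d}{dt}\int_M\psi\,\sigma=\int_M\big(\psi_t-\Gamma(\nabla\psi,\nabla u_t)\big)\sigma .
\end{align}
For Lagrangians this follows from (\ref{wedge}) and Stokes' theorem. For $\MH$ it follows by integrating by parts in $\partial_t\sigma=-n\ii\,\partial\overline\partial u_t\wedge\im(e^{-\ii\hat\theta}\Omega_u^{n-1})$.

The energy $\ME(u)=\int_0^1\!\int_Mu_t^2\,\sigma\,dt$ is a smooth functional on the open set of admissible functions in $C^2$. Let $u$ solve $F_0(u)=0$. By (\ref{transport}) with $\psi=u_t^2$, we have $\int_Mu_t^2\sigma=\ME(u)$ for every $t$. Applying (\ref{transport}) first to a variation $u+sf$, and then to $u$ with $\psi=u_tf$, gives
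\begin{align}\label{variation}
D\ME(u)[f]=2\int_0^1\!\!\int_Mu_t\big(f_t-\Gamma(\nabla u_t,\nabla f)\big)\sigma\,dt=2\int_Mu_tf\,\sigma\,\Big|_{t=0}^{t=1}.
\end{align}

Let $\varphi_s$, $0\leq s\leq1$, be a smooth path with $\|\varphi_s\|<\delta$, and let $u^s$ be the solution from $\varphi_0$ to $\varphi_s$. By Theorem \ref{ThmPDE} the $u^s$ are bounded in $C^5$. By Lemma \ref{LemComp}, $|u^s-u^{s'}|=O(|s-s'|)$. Interpolation gives $\|u^s-u^{s'}\|_{C^2}=O(|s-s'|^{3/5})$. So by Taylor's formula and (\ref{variation}),
\[
\ME(u^{s'})-\ME(u^s)=2\int_Mu^s_t(1,\cdot)\,(\varphi_{s'}-\varphi_s)\,\sigma+O(|s-s'|^{6/5}),
\]
where $\sigma$ is the volume form of $\varphi_s$. Hence $\ME(u^s)$ is differentiable in $s$, and its derivative is at most $2\ME(u^s)^{1/2}\big(\int_M(\partial_s\varphi_s)^2\sigma\big)^{1/2}$. Since $\ME(u^0)=0$,
\begin{align}\label{length}
\ME(u^1)^{1/2}\leq\int_0^1\Big(\int_M(\partial_s\varphi_s)^2\,\sigma\Big)^{1/2}ds .
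\end{align}

In $\MH$ the two sides are the lengths of the geodesic and of the path. In $\MO$, we first add constants to the $\varphi_s$ so that $\int_M\partial_s\varphi_s\,\sigma=0$. Then the right side of (\ref{length}) is the length of the path in the metric (\ref{metric}). The left side is at least the length of the geodesic, because subtracting the mean from $u_t$ can only decrease its $L^2$ norm. This completes the proofs of Theorems \ref{ThmLag} and \ref{ThmdHYM}.

\end{document}
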